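\documentclass[final,10pt,3p]{elsarticle}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\dV}{\,{\rm d}V_g}
\newcommand{\dS}{\,{\rm d}\sigma}
\newcommand{\Vol}{{\rm Vol}_g}
\newcommand{\II}{{\rm II}}
\newcommand{\dv}{{\rm div}}

\begin{document}

\begin{frontmatter}

\title{Eigenvalues on open manifolds of non-negative curvature:\\ the role of the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A conjecture attributed to Yau asserts that the Laplacian of a complete, non-compact Riemannian manifold with non-negative sectional curvature has no $L^2$-eigenvalue. We decide it in every dimension $n\geq2$:
\begin{itemize}
\item[(a)] For $n=2$ the conjecture is {\it true}. More precisely, the equation $\Delta_gu+\lambda u=0$, $\lambda>0$, has no non-zero solution in $L^p$ for $1\leq p\leq4$, and the exponent $4$ is optimal.
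\item[(b)] For every $n\geq3$ the conjecture is {\it false}. There is a complete, non-compact convex hypersurface of $\R^{n+1}$ with positive sectional curvature and infinitely many eigenvalues.
\end{itemize}
The proof of (a) rests on an inequality of Heisenberg-Pauli-Weyl type in which the squared distance is replaced by an arbitrary weight. An eigenfunction would be an extremal of this inequality, and a remainder term shows that no extremal exists.
\end{abstract}

\begin{keyword}
Embedded eigenvalue \sep non-negative curvature \sep uncertainty principle \sep Rellich theorem \sep convex hypersurface
\MSC[2020] Primary 58J50 \sep Secondary 53C21, 35P05
\end{keyword}

\end{frontmatter}

\section{Introduction and main results}

A free quantum particle in $\R^n$ has no bound states: it cannot have a definite energy and remain localized. In analytic terms, for $\lambda>0$ the equation
\[
\Delta u+\lambda u=0\quad\text{in }\R^n
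\]
has no non-zero square integrable solution. By the growth estimate of Rellich \cite{Rellich}, it has none in $L^p(\R^n)$ for $1\leq p\leq\frac{2n}{n-1}$, whereas the radial solution belongs to $L^p(\R^n)$ for every larger $p$.

Let now $(M,g)$ be an {\it open} manifold, that is, a smooth, connected, complete and non-compact Riemannian manifold without boundary. If its Ricci curvature is non-negative, the spectrum of $-\Delta_g$ is $[0,\infty)$, as in $\R^n$; see Wang \cite{Wang}. This leaves undecided whether eigenvalues are embedded in the spectrum, i.e., whether
\begin{equation}\label{helm}
\Delta_gu+\lambda u=0\quad\text{on }M
\end{equation}
can have a non-zero solution in $L^2(M)$. The following conjecture is usually attributed to Yau; see Schoen and Yau \cite{SY}, Escobar \cite{Escobar}, and Escobar and Freire \cite{EF}:
\begin{quote}
${\bf (Y)}_n$\ \ {\it The Laplacian of an open $n$-dimensional manifold with non-negative sectional curvature has no $L^2$-eigenvalue.}
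\end{quote}

Absence of eigenvalues is known under several additional hypotheses; see Tayoshi \cite{Tayoshi} and Escobar \cite{Escobar} (rotational symmetry), Karp \cite{Karp}, Escobar and Freire \cite{EF}, and Donnelly and Garofalo \cite{DG} (global polar coordinates together with bounds on the radial curvature), Donnelly \cite{Donnelly} (exhaustion functions with controlled derivatives), and Kumura \cite{Kumura} (decay conditions on the radial curvature of an end). When the curvature may change sign, embedded eigenvalues do occur; see e.g. Jitomirskaya and Liu \cite{JL}. Outside the symmetric setting, the positive results require pointwise control of the Hessian of a distance-like function, which the sign of the curvature alone does not give. To the best of our knowledge, ${\bf (Y)}_n$ has remained open even for surfaces.

In this paper we show that, for $n\geq2$, {\it the statement ${\bf (Y)}_n$ holds if and only if $n=2$.} We begin with the affirmative part.

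\begin{theorem}\label{thm-surface}{\rm [Two-dimensional case]}
Let $(M,g)$ be an open surface with Gaussian curvature $K\geq0$.
\begin{itemize}
\item[{\rm (i)}] {\rm [Rellich-type theorem]} If $\lambda>0$, $1\leq p\leq4$ and $u\in L^p(M)$ solves \eqref{helm}, then $u\equiv0$.
\item[{\rm (ii)}] {\rm [Spectrum]} The operator $-\Delta_g$ has no eigenvalue in $L^2(M)$.
\end{itemize}
\end{theorem}

\begin{remark}\rm
(a) We assume no symmetry, no pole, no upper bound on $K$ and no condition on the area growth.

(b) The exponent $4$ cannot be increased, since the Bessel function $J_0(\sqrt\lambda|x|)$ belongs to $L^p(\R^2)$ for every $p>4$. Thus the whole Euclidean range of exponents persists under non-negative curvature.

(c) Part (ii) says that the spectrum is purely continuous. We do not prove that it is absolutely continuous.
\end{remark}

In all higher dimensions the conjecture fails, even if the curvature is required to be positive.

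\begin{theorem}\label{thm-higher}{\rm [Higher-dimensional case]}
Let $n\geq3$ and write $x=(x_1,x')\in\R\times\R^{n-1}$. There are an integer $N\geq1$ and a number $\delta>0$ such that the graph $M\subset\R^{n+1}$ of
\begin{equation}\label{def-h}
h(x)=\frac{\delta+|x'|^{2N}}{1-\frac14x_1^2-|x'|^2},\qquad \tfrac14x_1^2+|x'|^2<1,
\end{equation}
with the induced metric $g$, has the following properties.
\begin{itemize}
\item[{\rm (i)}] {\rm [Geometry]} $(M,g)$ is an open manifold, diffeomorphic to $\R^n$, with positive sectional curvature.
\item[{\rm (ii)}] {\rm [Spectrum]} The operator $-\Delta_g$ has infinitely many distinct positive eigenvalues in $L^2(M)$.
\end{itemize}
\end{theorem}

\begin{remark}\rm
The eigenfunctions are odd in $x_1$. Using a symmetry to separate eigenvalues from the continuous spectrum is a familiar device for waveguides; see Evans, Levitin and Vassiliev \cite{ELV}. The point here is to reconcile it with convexity. The cross-sections of $M$ expand with the height, so one expects their frequencies to decrease and waves to escape. We arrange that the lowest odd frequency nevertheless approaches its limit from below.
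\end{remark}

The proof of Theorem \ref{thm-surface} has a parallel in the treatment of the Heisenberg-Pauli-Weyl principle by Krist\'aly \cite{Kristaly}. There, $u^2$ is integrated against the Laplacian of the squared distance, and integration by parts and the Cauchy-Schwarz inequality are applied. The sign of the curvature gives the Euclidean constant together with a non-negative remainder, which must vanish if an extremal exists. We also integrate $u^2$ against a Laplacian, but replace the squared distance by an {\it arbitrary} weight $f$. For solutions of \eqref{helm} on surfaces with $K\geq0$ we obtain
\begin{equation}\label{UP}
\left(\int_M|\nabla_gu|^4\dV\right)\left(\int_M(\Delta_gf)^2\dV\right)\geq\lambda^2\left(\int_Mu^2\Delta_gf\dV\right)^2,\quad f\in C_0^\infty(M).
\end{equation}
The Hessian of $f$ is now needed only in $L^2$, where Bochner's formula controls it. This way of testing a divergence-free tensor is borrowed from De Lellis and Topping \cite{DT}. On an open surface we may let $\Delta_gf$ tend to $u^2$, which gives $\int_M|\nabla_gu|^4\dV\geq\lambda^2\int_Mu^4\dV$. We then prove the {\it opposite} inequality, with the same constant and an explicit remainder. That step uses the classical auxiliary function $|\nabla_gu|^2+\lambda u^2$ from the maximum principles of Payne (see Sperb \cite{Sperb}) and the gradient estimates of Li and Yau \cite{LY}.

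\medskip
{\it Plan of the paper.} Section \ref{sec-prel} lists the known results that we use. In Section \ref{sec-surface} we establish the two opposite inequalities in quantitative form and deduce Theorem \ref{thm-surface}. Section \ref{sec-higher} contains the proof of Theorem \ref{thm-higher}.

\section{Preliminaries}\label{sec-prel}

Let $(M,g)$ be an open manifold. We write ${\rm d}V_g$ for its volume element, $B(x,\rho)$ for its metric balls, and $\nabla_g$, $\nabla_g^2$ and $\Delta_g=\dv\,\nabla_g$ for the gradient, the Hessian and the Laplacian. By completeness, $-\Delta_g$ is essentially self-adjoint on $C_0^\infty(M)$, and we denote its closure by the same symbol. Distributional solutions of \eqref{helm} are smooth. Taking real and imaginary parts, we may and do assume that all functions are real.

On a surface, Bochner's formula reads
\begin{equation}\label{bochner}
\tfrac12\Delta_g|\nabla_gf|^2=|\nabla_g^2f|^2+\langle\nabla_gf,\nabla_g\Delta_gf\rangle+K|\nabla_gf|^2.
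\end{equation}

\begin{theorem}\label{thm-volume}{\rm [Volume estimates]}
Let $(M,g)$ be an open $n$-dimensional manifold with non-negative Ricci curvature.
\begin{itemize}
\item[{\rm (a)}] {\rm (Bishop-Gromov)} For every $x\in M$, the function $\rho\mapsto\rho^{-n}\Vol(B(x,\rho))$ is non-increasing and does not exceed the volume of the Euclidean unit ball.
\item[{\rm (b)}] {\rm (Calabi, Yau; see \cite{Yau})} The volume of $M$ is infinite.
\item[{\rm (c)}] {\rm (Croke and Karcher \cite[Theorem A]{CK})} If $n=2$, then $\inf_{x\in M}\Vol(B(x,1))>0$.
\end{itemize}
\end{theorem}

The next statement combines the mean value inequality of Li and Schoen \cite{LS} with the gradient estimate of Cheng and Yau \cite{CY}.

\begin{theorem}\label{thm-mean}{\rm [Local estimate for harmonic functions]}
Let $(M,g)$ be an open $n$-dimensional manifold with non-negative Ricci curvature and let $1\leq p<\infty$. There is $C=C(n,p)$ such that every harmonic function $w$ on $M$ satisfies
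\[
\big(|w(x)|+|\nabla_gw(x)|\big)^p\leq\frac{C}{\Vol(B(x,1))}\int_{B(x,1)}|w|^p\dV,\quad x\in M.
\]
\end{theorem}

Fix $x_0\in M$. For $R\geq1$ we use the Lipschitz cutoff functions
\[
\eta_R=\min\big\{1,\ (2-d(x_0,\cdot)/R)_+\big\}.
\]
They have compact support, satisfy $|\nabla_g\eta_R|\leq1/R$ a.e., and increase to $1$ as $R\to\infty$. We recall the proof of the following standard fact.

\begin{lemma}\label{lem-dense}
If $(M,g)$ is open and has infinite volume, then every harmonic function in $L^2(M)$ vanishes, and $\{\Delta_gf:f\in C_0^\infty(M)\}$ is dense in $L^2(M)$.
\end{lemma}

\begin{proof}
Let $w\in L^2(M)$ be harmonic. Testing the equation with $\eta_R^2w$ gives
\[
\int_M\eta_R^2|\nabla_gw|^2\dV\leq4\int_Mw^2|\nabla_g\eta_R|^2\dV\leq\frac4{R^2}\int_Mw^2\dV.
\]
Hence $w$ is constant, and the constant is zero because the volume is infinite. Finally, an $L^2$-function orthogonal to every $\Delta_gf$ is harmonic by elliptic regularity, so it vanishes.
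\end{proof}

\section{Absence of eigenvalues on surfaces}\label{sec-surface}

Throughout this section $(M,g)$ is an open surface with $K\geq0$, and $u$ solves \eqref{helm} with $\lambda>0$. We set
\[
a=|\nabla_gu|^2,\qquad b=\lambda u^2,\qquad P=a+b.
\]

\subsection{An uncertainty principle with a free weight}

We prove \eqref{UP} with a curvature term.

\begin{theorem}\label{thm-UP}{\rm [Quantitative uncertainty principle]}
Assume that $u,|\nabla_gu|\in L^4(M)$. Then for every $f\in C_0^\infty(M)$,
\begin{equation}\label{UP-quant}
\left(\int_M|\nabla_gu|^4\dV\right)\left(\int_M\big((\Delta_gf)^2-2K|\nabla_gf|^2\big)\dV\right)\geq\lambda^2\left(\int_Mu^2\Delta_gf\dV\right)^2.
\end{equation}
Consequently,
\begin{equation}\label{lower}
\int_M|\nabla_gu|^4\dV\geq\lambda^2\int_Mu^4\dV.
\end{equation}
\end{theorem}

\begin{proof}
Consider the symmetric tensors
\[
E={\rm d}u\otimes{\rm d}u-\frac a2\,g,\qquad T=E+\frac b2\,g.
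\]
Since $\dim M=2$, the tensor $E$ is trace-free and $|E|^2=a^2/2$. By \eqref{helm},
\[
\dv\,T=\Delta_gu\,{\rm d}u+\tfrac12{\rm d}a-\tfrac12{\rm d}a+\lambda u\,{\rm d}u=0.
\]
Thus $\langle T,\nabla_g^2f\rangle$ is the divergence of a compactly supported vector field, and its integral is zero. Denoting by $F=\nabla_g^2f-\frac12(\Delta_gf)g$ the trace-free Hessian of $f$, we obtain
\begin{equation}\label{virial}
\frac12\int_Mb\,\Delta_gf\dV=-\int_M\langle E,F\rangle\dV.
\end{equation}
We have $|F|^2=|\nabla_g^2f|^2-\frac12(\Delta_gf)^2$, so integration of \eqref{bochner} gives
\[
\int_M|F|^2\dV=\frac12\int_M\big((\Delta_gf)^2-2K|\nabla_gf|^2\big)\dV.
\]
The Cauchy-Schwarz inequality in \eqref{virial} now yields
\[
\frac14\left(\int_Mb\,\Delta_gf\dV\right)^2\leq\left(\frac12\int_Ma^2\dV\right)\left(\frac12\int_M\big((\Delta_gf)^2-2K|\nabla_gf|^2\big)\dV\right),
\]
which is \eqref{UP-quant}. As $K\geq0$, inequality \eqref{UP} follows.

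By Theorem \ref{thm-volume}(b) and Lemma \ref{lem-dense}, there are $f_j\in C_0^\infty(M)$ with $\Delta_gf_j\to u^2$ in $L^2(M)$. Passing to the limit in \eqref{UP}, we get
\[
\left(\int_M|\nabla_gu|^4\dV\right)\left(\int_Mu^4\dV\right)\geq\lambda^2\left(\int_Mu^4\dV\right)^2,
\]
and this proves \eqref{lower}.
\end{proof}

\subsection{The opposite inequality}

\begin{theorem}\label{thm-reverse}{\rm [Reverse inequality with exact remainder]}
Assume that $u,|\nabla_gu|\in L^4(M)$. Then
\begin{equation}\label{upper}
\lambda^2\int_Mu^4\dV-\int_M|\nabla_gu|^4\dV=\frac1{2\lambda}\int_M\big(|\nabla_gP|^2+K|\nabla_gu|^4\big)\dV.
\end{equation}
\end{theorem}

\begin{proof}
{\it \underline{Step 1}.} We claim that, pointwise on $M$,
\begin{equation}\label{pointwise}
\dv\Big(\frac a2\nabla_gP+P\nabla_gb\Big)=|\nabla_gP|^2+Ka^2+2\lambda(a^2-b^2).
\end{equation}
Let $S=\nabla_g^2u+\lambda u\,{\rm Id}$, regarded as a symmetric endomorphism. If $h_1,h_2$ are the eigenvalues of $\nabla_g^2u$, then $h_1+h_2=-\lambda u$, so the eigenvalues of $S$ are $-h_2$ and $-h_1$. Hence
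\[
{\rm tr}\,S=\lambda u,\qquad|\nabla_g^2u|^2-\lambda^2u^2=-2h_1h_2=-2\det S.
\]
Direct differentiation gives
\begin{equation}\label{derivs}
\nabla_gP=2S\nabla_gu,\qquad\nabla_gb=2\lambda u\nabla_gu,\qquad\Delta_gb=2\lambda(a-b).
\end{equation}
By \eqref{bochner} we have $\Delta_ga=2|\nabla_g^2u|^2-2\lambda a+2Ka$. Adding $\Delta_gb$, we find
\begin{equation}\label{lapP}
\Delta_gP=-4\det S+2Ka.
\end{equation}
Apply the Cayley-Hamilton identity $S^2-\lambda uS+(\det S){\rm Id}=0$ to $\nabla_gu$ and take the scalar product with $4\nabla_gu$. In view of \eqref{derivs}, the result is
\[
-4a\det S=|\nabla_gP|^2-\langle\nabla_gb,\nabla_gP\rangle=\langle\nabla_ga,\nabla_gP\rangle.
\]
Together with \eqref{lapP}, this gives $a\Delta_gP=\langle\nabla_ga,\nabla_gP\rangle+2Ka^2$. Therefore
\[
\dv\Big(\frac a2\nabla_gP\Big)=\langle\nabla_ga,\nabla_gP\rangle+Ka^2.
\]
On the other hand, \eqref{derivs} shows that
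\[
\dv(P\nabla_gb)=\langle\nabla_gb,\nabla_gP\rangle+2\lambda(a^2-b^2).
\]
The sum of the last two relations is \eqref{pointwise}. We have not divided by $|\nabla_gu|$, so the identity holds at the critical points of $u$ as well.

{\it \underline{Step 2}.} By assumption, $a,b,P\in L^2(M)$. Multiplying \eqref{pointwise} by $\eta_R^2$ and integrating by parts, we obtain
\begin{equation}\label{cut}
I_R:=\int_M\eta_R^2\big(|\nabla_gP|^2+Ka^2\big)\dV=2\lambda\int_M\eta_R^2(b^2-a^2)\dV-J_R,
\end{equation}
where
\[
J_R=\int_M\eta_R\big\langle\nabla_g\eta_R,\ a\nabla_gP+2P\nabla_gb\big\rangle\dV.
\]
Note that $|\nabla_gb|=2\sqrt{\lambda ab}\leq\sqrt\lambda\,P$ and $\eta_Ra|\nabla_gP|\leq\frac12\eta_R^2|\nabla_gP|^2+\frac12P^2$. Since $K\geq0$, it follows that
\begin{equation}\label{error}
|J_R|\leq\frac{I_R}{2R}+\frac{\frac12+2\sqrt\lambda}{R}\int_MP^2\dV.
\end{equation}
Each $I_R$ is finite, so \eqref{cut} and \eqref{error} show that $I_R$ is bounded for $R\geq1$. Then \eqref{error} gives $J_R\to0$. We let $R\to\infty$ in \eqref{cut}, using monotone convergence on the left and dominated convergence on the right, and arrive at \eqref{upper}.
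\end{proof}

\subsection{Two-dimensional case: proof of Theorem \ref{thm-surface}}

(i) Let $u\in L^p(M)$, $1\leq p\leq4$. We first check that $u,|\nabla_gu|\in L^4(M)$.

The function $w(x,s)=e^{\sqrt\lambda s}u(x)$ is harmonic on the product $M\times\R$, which has non-negative Ricci curvature. The unit ball of the product centered at $(x,0)$ lies in $B(x,1)\times(-1,1)$ and contains $B(x,\frac12)\times(-\frac12,\frac12)$. By Theorem \ref{thm-volume}(a) and (c), its volume is at least $\frac14\inf_{y\in M}\Vol(B(y,1))>0$. Theorem \ref{thm-mean} therefore shows that $G=|u|+|\nabla_gu|$ satisfies
\[
G(x)^p\leq C\int_{B(x,1)}|u|^p\dV,\quad x\in M,
\]
with $C$ independent of $x$. In particular, $G$ is bounded. Integrating in $x$, and using Fubini's theorem and $\Vol(B(y,1))\leq\pi$, we also get
\[
\int_MG^p\dV\leq C\pi\int_M|u|^p\dV.
\]
Thus $G\in L^p(M)\cap L^\infty(M)\subset L^4(M)$.

Theorems \ref{thm-UP} and \ref{thm-reverse} now apply. The left-hand side of \eqref{upper} is non-positive by \eqref{lower}, while both terms on its right-hand side are non-negative. Hence $\nabla_gP\equiv0$, and $P$ is constant. Since $P\in L^2(M)$ and $M$ has infinite area, $P\equiv0$. As $\lambda u^2\leq P$, we conclude that $u\equiv0$.

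(ii) The operator $-\Delta_g$ is non-negative. Positive eigenvalues are excluded by (i) with $p=2$, and the eigenvalue $0$ is excluded by Lemma \ref{lem-dense}. \hfill$\square$

\begin{remark}\rm
Relations \eqref{UP-quant} and \eqref{upper} also hold on closed surfaces. In that case, however, $\Delta_gf$ has mean zero and cannot approximate $u^2$, so \eqref{lower} is lost. For a coordinate function on the unit sphere, for instance, $\lambda=2$ and both sides of \eqref{upper} equal $16\pi/15$.
\end{remark}

\section{Eigenvalues on convex hypersurfaces}\label{sec-higher}

Let $n\geq3$ and put
\[
q(x)=\tfrac14x_1^2+|x'|^2,\qquad\Omega=\{q<1\}\subset\R^n,\qquad\Sigma=\partial\Omega.
\]
A function on $\Sigma$, or on the graph $M$, is called {\it odd} if it changes sign under the isometry $x_1\mapsto-x_1$.

\subsection{Choice of the parameters}

Denote by $g_\Sigma$, $\nabla_\Sigma$ and ${\rm d}\sigma$ the metric, the gradient and the volume element of the ellipsoid $\Sigma$. Let $\nu=\nabla q/|\nabla q|$ be its outer unit normal. Its second fundamental form $\II=\langle{\rm d}\nu(\cdot),\cdot\rangle$ is the restriction of $\nabla^2q/|\nabla q|$ to the tangent spaces, and we set $H={\rm tr}\,\II$.

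Let $\mu>0$ be the lowest eigenvalue of $-\Delta_\Sigma$ on odd functions. Thus
\begin{equation}\label{gap}
\int_\Sigma|\nabla_\Sigma w|^2\dS\geq\mu\int_\Sigma w^2\dS\quad\text{for every odd }w\in H^1(\Sigma).
\end{equation}
Equivalently, $\mu$ is the first Dirichlet eigenvalue of $\Sigma\cap\{x_1>0\}$. Let $v\in C^\infty(\Sigma)$ be the corresponding odd eigenfunction, positive for $x_1>0$ and normalized by $\int_\Sigma v^2\dS=1$. Define
\[
W=2\,\II(\nabla_\Sigma v,\nabla_\Sigma v)-H\big(|\nabla_\Sigma v|^2-\mu v^2\big).
\]
As we shall see, $\int_\Sigma\varphi W\dS$ is the first variation of the Rayleigh quotient of $v$ when $\Sigma$ moves inwards with speed $\varphi$. The next lemma provides a positive speed for which this variation is negative.

\begin{lemma}\label{lem-sign}
There are an integer $N\geq1$ and a number $\delta>0$ such that the functions $\psi(x)=\delta+|x'|^{2N}$ on $\R^n$ and $\varphi=\psi/|\nabla q|$ on $\Sigma$ satisfy
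\[
\gamma:=-\int_\Sigma\varphi W\dS>0.
\]
\end{lemma}

\begin{proof}
Consider the equator $\Gamma=\Sigma\cap\{x_1=0\}$. Along $\Gamma$ we have $|\nabla q|=2$. The principal curvatures there are $\frac14$, in the direction $e_1$, and $1$, with multiplicity $n-2$. Moreover, $v=0$ on $\Gamma$, and by Hopf's lemma $\nabla_\Sigma v$ is a non-zero multiple of $e_1$ at every point of $\Gamma$. Since $n\geq3$,
\begin{equation}\label{equator}
W=\Big(\frac14-(n-2)\Big)|\nabla_\Sigma v|^2<0\quad\text{on }\Gamma.
\end{equation}
On $\Sigma$ one has $|x'|\leq1$, with equality exactly on $\Gamma$. By continuity there is $r\in(0,1)$ such that $W<0$ on $\Sigma\cap\{|x'|\geq r\}$. Fixing $r<r'<1$, we get
\[
\int_\Sigma\frac{|x'|^{2N}W}{|\nabla q|}\dS\leq C_1r^{2N}-C_2(r')^{2N}
\]
with $C_1,C_2>0$ independent of $N$. We choose $N$ so large that this is negative, and then take $\delta>0$ sufficiently small.
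\end{proof}

\subsection{Higher-dimensional case: proof of Theorem \ref{thm-higher}}

Fix $N$ and $\delta$ as in Lemma \ref{lem-sign}. The function \eqref{def-h} is $h=\psi/(1-q)$, and $M=\{(x,t)\in\Omega\times\R:t=h(x)\}$.

(i) Since $h\to\infty$ at $\partial\Omega$, the graph is a closed, unbounded subset of $\R^{n+1}$. Hence it is complete and non-compact. It is diffeomorphic to $\Omega$, and so to $\R^n$.

The function $\beta=\sqrt\psi$ is smooth and positive. It is convex, being the composition of the convex function $|x'|^N$ with the increasing convex function $s\mapsto\sqrt{\delta+s^2}$, $s\geq0$. Setting $\xi={\rm d}\beta+\frac{\beta}{1-q}\,{\rm d}q$, we compute
\[
\nabla^2h=\frac2{1-q}\,\xi\otimes\xi+\frac{2\beta}{1-q}\,\nabla^2\beta+\frac{\beta^2}{(1-q)^2}\,\nabla^2q.
\]
The first two terms are non-negative and the last is positive definite. Thus the second fundamental form of $M$ is definite, and the Gauss equation shows that all sectional curvatures are positive.

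(ii) We proceed in four steps.

{\it \underline{Step 1}.} We determine the metric at infinity. The cross-section of $M$ at height $t>0$ is $\{q+\psi/t=1\}$. Since $\psi$ is bounded on $\Omega$, for large $t$ it lies in any prescribed tubular neighborhood of $\Sigma$. By the implicit function theorem and the compactness of $\Sigma$, the equation
\[
q\big(y-\rho\nu(y)\big)+\tau\psi\big(y-\rho\nu(y)\big)=1,\qquad y\in\Sigma,
\]
has a unique small solution $\rho=\rho(\tau,y)$ for $|\tau|$ small. This solution is smooth, and $\rho=\tau\varphi(y)+\tau^2\rho_1(\tau,y)$ with $\rho_1$ smooth. Consequently, for $t_0$ large,
\[
(t,y)\longmapsto\big(Y(t,y),t\big),\qquad Y(t,y)=y-\rho(1/t,y)\nu(y),
\]
is a diffeomorphism of $(t_0,\infty)\times\Sigma$ onto $M\cap\{t>t_0\}$. It commutes with $x_1\mapsto-x_1$, by the uniqueness of $\rho$. The sets $M\cap\{t\leq t_1\}$ are compact.

We have $\partial_tY=O(t^{-2})$ and ${\rm d}_yY={\rm Id}-\rho\,{\rm d}\nu-\nu\,{\rm d}_y\rho$. The last term is normal to $\Sigma$ and of size $O(t^{-1})$. Hence, in these coordinates,
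\begin{equation}\label{metric}
g={\rm d}t^2+g_\Sigma-\frac{2\varphi}{t}\,\II+O(t^{-2}),\qquad
{\rm d}V_g=\Big(1-\frac{\varphi H}{t}+O(t^{-2})\Big)\,{\rm d}t\dS.
\end{equation}
The errors are measured in the product metric and are uniform in $y$.

{\it \underline{Step 2}.} The reflection is an isometry, so the odd functions form a reducing subspace of $L^2(M)$ for $-\Delta_g$. Let $L$ be the self-adjoint restriction of $-\Delta_g$ to this subspace. We show that
\begin{equation}\label{ess}
\sigma_{\rm ess}(L)\subset[\mu,\infty).
\end{equation}
Let $\varepsilon\in(0,1)$. By \eqref{metric}, and by \eqref{gap} applied on each slice, there is $t_1>t_0$ such that
\begin{equation}\label{far}
\int_M|\nabla_gw|^2\dV\geq(1-\varepsilon)\mu\int_Mw^2\dV
\end{equation}
for every odd $w\in H^1(M)$ supported in $\{t\geq t_1\}$. Choose a smooth function $\zeta=\zeta(t)$ which vanishes for $t\leq t_1$ and equals $1$ for $t\geq t_1+1$.

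Given $\lambda\in\sigma_{\rm ess}(L)$, Weyl's criterion provides odd functions $w_k$ in the domain of $L$ such that $\|w_k\|_{L^2}=1$, $w_k\rightharpoonup0$ and $(L-\lambda)w_k\to0$ in $L^2(M)$. This sequence is bounded in $H^1(M)$, so it tends to zero in $L^2$ on compact sets. Therefore $\int_M\zeta^2w_k^2\dV\to1$, and
\[
\int_M|\nabla_g(\zeta w_k)|^2\dV=\int_M\zeta^2w_k\,Lw_k\dV+\int_M|\nabla_g\zeta|^2w_k^2\dV\longrightarrow\lambda.
\]
Applying \eqref{far} to $\zeta w_k$, we get $\lambda\geq(1-\varepsilon)\mu$. Letting $\varepsilon\to0$ proves \eqref{ess}.

{\it \underline{Step 3}.} We construct an infinite-dimensional space of odd functions in $C_0^\infty(M)$ on which the form
\[
Q(w)=\int_M\big(|\nabla_gw|^2-\mu w^2\big)\dV
\]
is negative definite. For $\chi\in C_0^\infty(t_0,\infty)$, the function $w(t,y)=\chi(t)v(y)$ is odd. By \eqref{metric},
\[
|\nabla_gw|^2=\chi'^2v^2+\chi^2\Big(|\nabla_\Sigma v|^2+\frac{2\varphi}{t}\,\II(\nabla_\Sigma v,\nabla_\Sigma v)\Big)+O(t^{-2})\big(\chi'^2+\chi^2\big),
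\]
with constants independent of $\chi$. We subtract $\mu\chi^2v^2$, multiply by the volume density in \eqref{metric} and integrate over $\Sigma$. In the coefficient of $\chi^2$, the leading term is $\int_\Sigma(|\nabla_\Sigma v|^2-\mu v^2)\dS=0$, and the next term is $t^{-1}\int_\Sigma\varphi W\dS=-\gamma/t$. Thus there is $t_2>t_0$ such that
\begin{equation}\label{coulomb}
Q(\chi v)\leq\int_{t_2}^\infty\Big(2\chi'^2-\frac{\gamma}{2t}\,\chi^2\Big)\,{\rm d}t\quad\text{for all }\chi\in C_0^\infty(t_2,\infty).
\end{equation}
Fix a non-zero $\chi_0\in C_0^\infty(1,2)$ and put $\chi_j(t)=\chi_0(2^{-j}t)$. For all large $j$, \eqref{coulomb} gives
\[
Q(\chi_jv)\leq2^{1-j}\int_1^2\chi_0'(s)^2\,{\rm d}s-\frac\gamma2\int_1^2\frac{\chi_0(s)^2}{s}\,{\rm d}s<0.
\]
These functions $\chi_jv$ have pairwise disjoint supports, so $Q$ is negative definite on their linear span.

{\it \underline{Step 4}.} By Step 3 and the min-max principle, the spectral subspace of $L$ corresponding to $[0,\mu)$ has infinite dimension. By \eqref{ess}, the spectrum of $L$ in $[0,\mu)$ consists of isolated eigenvalues of finite multiplicity. Hence there are infinitely many distinct eigenvalues in this interval. They are eigenvalues of $-\Delta_g$, and they are positive by Theorem \ref{thm-volume}(b) and Lemma \ref{lem-dense}. \hfill$\square$

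\begin{remark}\rm
(a) The dimension enters only through \eqref{equator}. For $n=2$, $\Sigma$ is a convex curve and $W=H(|\nabla_\Sigma v|^2+\mu v^2)\geq0$. The construction then fails, in agreement with Theorem \ref{thm-surface}.

(b) For $n\geq4$ one may use $q(x)=|x|^2$ instead, and the exponent becomes explicit. In this case $\mu=n-1$, $v$ is a multiple of $x_1$, and $W$ is a positive multiple of $(3-n)(1-x_1^2)+(n-1)^2x_1^2$. With respect to the weight $|x'|^8$ on the unit sphere, the mean of $x_1^2$ is $\frac1{n+8}$, so the mean of the last expression is $\frac{22-6n}{n+8}<0$. Hence the conclusions of Theorem \ref{thm-higher} hold for the graph of $(\delta+|x'|^8)/(1-|x|^2)$ when $\delta>0$ is small.

(c) The sign condition in Theorem \ref{thm-surface} cannot be replaced by $|K|=O(d(x_0,\cdot)^{-3})$. Take a rotationally symmetric plane whose metric is ${\rm d}t^2+(1+1/t)^2{\rm d}\theta^2$ for large $t$, so that $K=O(t^{-3})$. Steps 2--4 apply with the reflection $\theta\mapsto-\theta$, $\mu=1$, $v=\pi^{-1/2}\sin\theta$ and $\gamma=2$, and they give infinitely many eigenvalues.
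\end{remark}

\end{document}
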